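\documentclass[12pt,a4paper]{amsart}
\usepackage[hmargin=28mm,vmargin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\m}[1]{\langle #1\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Cubical hulls in coarse median algebras]{Cubical hulls in coarse median algebras: connectivity, rank and the growth of intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F65, 20F67, 20F69}
\keywords{Coarse median algebras, CAT(0) cube complexes, rank, interval growth}

\begin{abstract}
Niblo, Wright and Zhang showed that a coarse median algebra of bounded valency is a coarse median space for its induced metric. We prove that this space is always quasi-geodesic and of finite rank $n$, and that its intervals grow exactly like $r^n$. We also prove that in every quasi-geodesic coarse median space of rank $n$, with no assumption of bounded geometry, hulls of finite sets are uniformly modelled by CAT(0) cube complexes of dimension at most $n$. The corresponding global statement is false: we construct a bounded valency coarse median algebra with no coarsely median-preserving quasi-isometry to any CAT(0) cube complex.
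\end{abstract}
\maketitle

\section{Introduction}

Bowditch's coarse median spaces \cite{B13} are spaces in which finite configurations of points behave, up to bounded error, like configurations in a CAT(0) cube complex. The comparison is algebraic. It does not ask the cube complex to reproduce distances, or to account for the points lying between those of the configuration. Many applications therefore assume more: that the space is quasi-geodesic, that its rank is finite, or that whole intervals resemble cube complexes. We will show that for coarse median algebras of bounded valency all three properties follow from the axioms.

\subsection{Coarse median algebras}
Let $X$ carry a symmetric ternary operator with $\m{a,a,b}=a$, and write $[a,b]=\{\m{a,x,b}:x\in X\}$. Following Niblo, Wright and Zhang \cite{NWZ}, call $X$ a \emph{coarse median algebra} if these intervals are finite and the intervals between the two sides of the five point identity
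\begin{equation}\label{five}
\m{a,b,\m{x,y,z}}=\m{\m{a,b,x},\m{a,b,y},z}
\end{equation}
have bounded cardinality. It has \emph{bounded valency} if for each $r$ the number of $y$ with $\sharp[x,y]\le r$ is bounded independently of $x$. Its \emph{induced metric} is
\[
d(a,b)=\min\Big\{\sum_{i=1}^k(\sharp[x_{i-1},x_i]-1):a=x_0,x_1,\dots,x_k=b\Big\}.
\]
By \cite[Theorem 1.4 and Lemma 6.2]{NWZ}, this metric makes a bounded valency coarse median algebra into a coarse median space of bounded geometry. We strengthen the conclusion under the same hypothesis.

The iterated medians of \cite{SW} are given by $\m{a_1;x}=a_1$ and $\m{a_1,\dots,a_{k+1};x}=\m{\m{a_1,\dots,a_k;x},a_{k+1},x}$. The \emph{hull} of $A=(a_1,\dots,a_p)$ is
\[
H(A)=\{\m{a_1,\dots,a_p;x}:x\in X\}.
\]
For $p=2$ this is the interval, and in a median algebra it is the convex hull.

\begin{defn}
A coarse median space $X$ has \emph{cubical hulls of dimension $n$} if for every $p$ there is $C$ with the following property. For each $p$-tuple $A$ there are a finite CAT(0) cube complex $Q$ of dimension at most $n$ and a $(C,C)$-quasi-isometry $Q\to H(A)$ which preserves medians up to error $C$.
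\end{defn}

\begin{thm}\label{main}
Let $X$ be a coarse median algebra of bounded valency, with induced metric $d$. Then:
\begin{enumerate}
\item $(X,d)$ is quasi-geodesic;
\item $X$ has finite rank, say $n$;
\item $X$ has cubical hulls of dimension $n$;
\item there is $C$ such that, for all $r\ge1$,
\begin{equation}\label{growth}
C^{-1}r^n\le\max\{\sharp[a,b]:d(a,b)\le r\}\le Cr^n.
\end{equation}
\end{enumerate}
\end{thm}

Part (1) adds existence to the uniqueness theorem \cite[Theorem 1.5]{NWZ}. Every bounded valency coarse median algebra has, up to quasi-isometry, exactly one quasi-geodesic coarse median metric of bounded geometry.

\subsection{Cubical hulls}
Part (3) needs no local finiteness.

\begin{thm}\label{hulls}
Every quasi-geodesic coarse median space of rank at most $n$ has cubical hulls of dimension $n$.
\end{thm}

The dimension is optimal, by the definition of rank. Cubical models for hulls were constructed by Behrstock, Hagen and Sisto for hierarchically hyperbolic spaces \cite[Theorem 2.1]{BHS}, and by Bowditch for coarse median spaces with a suitable family of projections to hyperbolic spaces \cite[Theorem 1.3]{B18}. In general their existence has been taken as an extra axiom. The case $p=2$ is the condition of \emph{quasicubical intervals} of Haettel, Hoda and Petyt \cite{HHP}. Models for all finite sets define the \emph{strong coarse median}, or \emph{locally quasicubical}, spaces of Petyt and Zalloum \cite{PZ}, who show that such spaces are quasi-isometric to coarsely injective ones. Theorem \ref{hulls} makes the extra axiom redundant for quasi-geodesic spaces of finite rank.

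\subsection{Rank and interval growth}
For spaces of bounded geometry and rank $n$, Bowditch bounded the growth of intervals by $o(r^{n+\eps})$ for every $\eps>0$ \cite[Proposition 9.8]{B14}. In \cite[Theorem 4.15]{NWZ} this bound is shown to characterise rank. We remove both the $\eps$ and the assumption that the rank is finite.

\begin{thm}\label{rank}
Every quasi-geodesic coarse median space of bounded geometry has finite rank $n$ and satisfies \eqref{growth}.
\end{thm}

In particular every finitely generated coarse median group has finite rank. It therefore has Property A, by the theorem of \v Spakula and Wright \cite{SW}.

\subsection{Global models}
One would like to replace the models of Theorem \ref{main}(3) by a single cube complex, as Petyt did for mapping class groups \cite{P}. This cannot be done in general.

\begin{thm}\label{noglobal}
There is a bounded valency coarse median algebra which has no coarsely median-preserving quasi-isometric embedding in a finite dimensional CAT(0) cube complex, and no coarsely median-preserving quasi-isometry to any CAT(0) cube complex.
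\end{thm}

We do not know whether such an example can be a group.

\subsection{Outline of the paper}
Section \ref{prelim} fixes notation and gives a principle for transferring median calculations to the coarse setting. In Section \ref{finite} we prove connectivity and finiteness of rank. In Section \ref{coords} we construct a bounded number of real coordinates on each interval. These are used in Section \ref{models} to prove Theorems \ref{main}, \ref{hulls} and \ref{rank}. Section \ref{example} contains the proof of Theorem \ref{noglobal}.

\section{Preliminaries}\label{prelim}

\subsection{Metrics and median algebras}
We write $x\sim_\lambda y$ for $d(x,y)\le\lambda$. A \emph{$D$-path} is a finite sequence with steps of length at most $D$, and \emph{$D$-components} are defined accordingly. \emph{Bounded geometry} means that balls of each fixed radius have bounded cardinality. We give $\R^N$ the supremum norm and the coordinatewise median.

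A \emph{median algebra} is a set with a symmetric operator satisfying $\m{a,a,b}=a$ and \eqref{five}. We use the following standard facts; see \cite{B13,Rol}. Morphisms to $\{0,1\}$ separate points. The map $\m{a,b,\cdot}$ is a morphism onto $[a,b]$. This interval is a distributive lattice for $x\wedge y=\m{a,x,y}$ and $x\vee y=\m{b,x,y}$, and if $x\not\le y$ then some prime filter contains $x$ but not $y$. A median algebra with finite intervals is the vertex set of a CAT(0) cube complex, whose edges are the two-element intervals. We give it the edge-path metric.

We also use Dilworth's theorem \cite{Dil}: a partially ordered set, finite or not, with no antichain of size $m+1$ can be partitioned into at most $m$ chains.

\subsection{Coarse median spaces}
By \cite[Theorem 3.1]{NWZ4}, a \emph{coarse median space} can be defined as a metric space with a symmetric operator such that $\m{a,a,b}=a$ and, for some integer $K\ge1$, identity \eqref{five} holds up to error $K$ and
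\[
d(\m{a,b,c},\m{a',b,c})\le Kd(a,a')+K.
\]
A \emph{$C$-quasi-morphism} is a map preserving medians up to error $C$. All our constants may depend on the space $X$.

The next lemma is a form of a familiar principle; compare \cite{B13,NWZ4}.

\begin{lem}\label{transfer}
Let $s_1,t_1,\dots,s_k,t_k,s,t$ be median terms in finitely many variables. Suppose that in $\{0,1\}$ the equations $s_i=t_i$ together imply $s=t$. Then for each $\lambda$ there is $\lambda'$ such that in $X$ the relations $s_i\sim_\lambda t_i$ together imply $s\sim_{\lambda'}t$.
\end{lem}

\begin{proof}
Call two terms equivalent if their values are uniformly close over all substitutions satisfying the relations $s_i\sim_\lambda t_i$. This is a congruence on the algebra of terms, and the quotient is a median algebra in which $s_i=t_i$. If $s\ne t$ there, a morphism to $\{0,1\}$ separating them contradicts the hypothesis.
\end{proof}

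If $x\in[a,b]$ then $\m{a,x,b}$ is uniformly close to $x$, so membership of an interval can serve as a hypothesis in this lemma.

\subsection{Rank}
A \emph{$\lambda$-frame of rank $m$} is a tuple $(o,q;e_1,\dots,e_m)$ with
\[
\m{o,e_i,q}\sim_\lambda e_i,\qquad \m{e_i,o,e_j}\sim_\lambda o\quad(i\ne j).
\]
Its \emph{edges} are the pairs $(o,e_i)$, and its \emph{size} is $\min_i d(o,e_i)$.

\begin{prop}[{\cite[Theorem 4.11]{NWZ4}}]\label{frames}
A coarse median space has rank at most $n$ if and only if, for each $\lambda$, its $\lambda$-frames of rank $n+1$ have bounded size.
\end{prop}

The cited statement asks that $e_i\in[o,q]$. This is arranged by replacing $e_i$ with $\m{o,e_i,q}$.

\section{Finite rank and connectivity}\label{finite}

\subsection{Bounding the rank}
A large frame of rank $m$ gives $m$ distinct points near its corner, but in a ball whose radius depends on the error $\lambda$. We remove this dependence by moving the corner.

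\begin{prop}\label{bound}
Let $X$ be a coarse median space of bounded geometry and let $D>0$. There is $n\ge1$ such that, for each $\lambda$, the $\lambda$-frames of rank $n+1$ with $o,e_1,\dots,e_{n+1}$ in a single $D$-component have bounded size.
\end{prop}

\begin{proof}
Write $x\wedge y=\m{o,x,y}$ and $\pi(x)=\m{c,c',x}$. The following implications hold in $\{0,1\}$:
\begin{align}
(e\wedge e')\wedge c=(e\wedge e')\wedge c'&\ \Longrightarrow\ \m{\pi(e\wedge x),\pi(o),\pi(e'\wedge x')}=\pi(o),\label{imp1}\\
\pi(e)=\pi(o)&\ \Longrightarrow\ c\wedge e=c'\wedge e.\label{imp2}
\end{align}
Indeed, both are trivial if $c=c'$, and otherwise $\pi$ is the identity. Let $\rho$ be the error given by Lemma \ref{transfer} for \eqref{imp1} when its hypothesis holds exactly. Put $D'=KD+K$ and $D''=KD'+K$, and let $n$ bound the cardinality of balls of radius $\rho+D''$.

Fix $m$ and $\lambda$, and suppose there are arbitrarily large $\lambda$-frames $(o,q;e_1,\dots,e_m)$ of the stated kind. We show that $m\le n$. Let $T$ and $r$ be large, and take such a frame of size at least $Tr$. Projecting a $D$-path gives a $D'$-path in $[o,e_i]$ from $o$ to $e_i$. So for $1\le k\le T$ there is $x_{ik}\in[o,e_i]$ with $kr\le d(o,x_{ik})\le kr+D'$. Set $c_k=\m{x_{1k},\dots,x_{mk};q}$. By Lemma \ref{transfer}, $c_k\wedge e_i$ is close to $x_{ik}$, with an error depending only on $m$ and $\lambda$.

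For $i\ne j$ the point $(e_i\wedge e_j)\wedge c_k$ lies in $B(o,K\lambda+K)$. If $T$ is large in terms of $m$ and $\lambda$, bounded geometry therefore gives $k<l$ such that
\[
(e_i\wedge e_j)\wedge c_k=(e_i\wedge e_j)\wedge c_l\qquad\text{for all }i\ne j.
\]
Take $c=c_k$ and $c'=c_l$. Since $d(x_{ik},x_{il})\ge r-D'$, implication \eqref{imp2} shows that $d(\pi(e_i),\pi(o))>\rho$ for all $i$ once $r$ is large.

The map $x\mapsto\pi(e_i\wedge x)$ sends a $D$-path from $o$ to $e_i$ to a $D''$-path from $\pi(o)$ to $\pi(e_i)$. Choose $y_i$ on this path with $\rho<d(\pi(o),y_i)\le\rho+D''$. By \eqref{imp1} we have $\m{y_i,\pi(o),y_j}\sim_\rho\pi(o)$ for $i\ne j$, so $y_i\ne y_j$. Hence $m\le n$.
\end{proof}

\subsection{Coarse maxima}
Santos \cite{San} constructs coarse meets in finite rank with an error independent of the number of points. We need a version for spaces not yet known to be connected. The use of minimax below is similar to that in sample compression \cite{MY}.

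On $[a,b]$ put $x\sqcup y=\m{a,\m{x,y,b},b}$, and write $x\le_Cy$ if $x\sqcup y\sim_Cy$.

\begin{lem}\label{max}
Let $X$ and $D$ be as in Proposition \ref{bound}. There is $C$ with the following property. If a non-empty finite set $S\subseteq[a,b]$ is closed under $\sqcup$ and lies in one $D$-component, then some $w\in S$ satisfies $x\le_Cw$ for all $x\in S$.
\end{lem}

\begin{proof}
Take $n$ from Proposition \ref{bound}. Form joins with $\sqcup$, in order of the indices. Given $x_1,\dots,x_{n+1}\in S$, let $o$ be their join and $e_i$ the join of all but $x_i$. By Lemma \ref{transfer}, $(o,a;e_1,\dots,e_{n+1})$ is a frame with uniform error. So some $e_i$ is uniformly close to $o$.

Now take $x_1,\dots,x_{2n+1}\in S$, and let $w_i$ be the join of all but $x_i$. By the previous paragraph and Lemma \ref{transfer}, there is a uniform $C_0$ such that any $n+1$ indices include one with $x_i\le_{C_0}w_i$. So this relation holds for at least $n+1$ indices. Choose the $x_i$ independently according to a probability measure $P$ on $S$. Averaging gives $w\in S$ with
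\begin{equation}\label{half}
P\{x:x\le_{C_0}w\}\ge\tfrac{n+1}{2n+1}>\tfrac12 .
\end{equation}
As $P$ was arbitrary, the minimax theorem gives a probability measure $P'$ on $S$ with $P'\{z:x\le_{C_0}z\}>\frac12$ for every $x\in S$. Choose $w$ satisfying \eqref{half} for $P'$. For each $x$ there is then $z$ with $x\le_{C_0}z\le_{C_0}w$, and Lemma \ref{transfer} completes the proof.
\end{proof}

\subsection{The induced metric is quasi-geodesic}

\begin{thm}\label{qg}
The induced metric on a bounded valency coarse median algebra $X$ is bi-Lipschitz to the edge-path metric of a connected graph with vertex set $X$.
\end{thm}

\begin{proof}
Recall that $(X,d)$ is a coarse median space of bounded geometry. Put $D=K^2+K$. Write $x\equiv x'$ if, for all $y,z$, the points $\m{x,y,z}$ and $\m{x',y,z}$ lie in the same $D$-component. Points at distance at most $K$ are equivalent. Taking $y=x$ and $z=x'$ shows that each class lies in one $D$-component. Since
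\[
\m{\m{x,s,t},y,z}\sim_K\m{x,\m{s,y,z},\m{t,y,z}},
\]
the relation is a congruence. The quotient is a median algebra with finite intervals, so any two classes are joined by a chain of adjacent classes.

We bound the distance between adjacent classes $A$ and $B$. Choose $a\in A$ and $b\in B$, so that $[a,b]\subseteq A\cup B$. Lemma \ref{max} applies to $A\cap[a,b]$ and gives a coarse maximum $a'$ of this set. Exchanging $a$ and $b$ gives a coarse minimum $b'$ of $B\cap[a,b]$. Put $b''=\m{a',b',b}$, which lies in $B$.

Let $y\in[a',b'']$ and $x=\m{a,y,b}$. Then $x$ is coarsely below $a'$ or coarsely above $b'$. In $\{0,1\}$ with $a=0$ and $b=1$, we have $a'\le y=x\le b''=\max(a',b')$, so these alternatives give $y=a'$ and $y=b''$ respectively. The case $a=b$ is trivial. By Lemma \ref{transfer}, $[a',b'']$ is covered by two balls of uniform radius. Hence $d(a',b'')<\sharp[a',b'']$ is uniformly bounded.

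It follows that $X$ is a single $D_1$-component for some $D_1$. Put $D_2=KD_1+K$. Projecting a $D_1$-path from $x$ to $y$ into $[x,y]$ and deleting loops gives a $D_2$-path with at most $\sharp[x,y]-1$ steps. Doing this along a chain which realises $d(x,y)$ gives a $D_2$-path with at most $d(x,y)$ steps. So the graph joining points at distance at most $D_2$ is as required.
\end{proof}

\section{Coordinates on intervals}\label{coords}

In this section and the next, $X$ is a quasi-geodesic coarse median space of rank at most $n$. Changing the metric within its quasi-isometry class, we assume that it is the edge-path metric of a connected graph. After increasing $K$, the median is $K$-Lipschitz in each variable.

A \emph{chart} is a bounded map $F:X\to\R^N$ which is $1$-Lipschitz and a $1$-quasi-morphism. Its coordinates are contractions in the sense of \cite{HHP}. Our aim is the following result, in which it is essential that $N$ does not depend on $\lambda$.

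\begin{prop}\label{chart}
There is $N$ such that for every $\lambda$ there is $R$ with the following property. For all $a,b\in X$ there is a chart $F:X\to\R^N$ such that any $x,y\in[a,b]$ with $\|F(x)-F(y)\|\le\lambda$ satisfy $d(x,y)\le R$.
\end{prop}

\subsection{Hidden frames}
Given $a,b$, write $x\wedge y=\m{a,x,y}$ and $x\vee y=\m{b,x,y}$. A \emph{hidden $\lambda$-frame} for a chart $F$ is a $\lambda$-frame $(o,b;e_1,\dots,e_m)$ such that
\[
\m{a,o,b}\sim_\lambda o\qquad\text{and}\qquad\|F(e_i)-F(o)\|\le\lambda\ \text{ for all }i.
\]
We prove the following statement by downward induction on $m$.

\begin{quote}
$P(m)$: There is $N$ such that for every $\lambda$ there is $R$ such that each pair $a,b$ has a chart $F:X\to\R^N$ whose hidden $\lambda$-frames of rank $m+1$ all have size less than $R$.
\end{quote}

Proposition \ref{frames} gives $P(n)$, with $F=0$. Assume $P(m)$ for some $m\ge1$, and fix the error $\lambda_0>0$ for which $P(m-1)$ is to be proved. We use two operations on hidden frames. Their constants do not depend on $a$, $b$ or the chart.

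\emph{Shrinking.} Given a hidden $\lambda_0$-frame of size at least $r$, project a path to choose $e_i'\in[o,e_i]$ with $r\le d(o,e_i')\le r+K$. Then $\|F(e_i')-F(o)\|\le\lambda_0+1$. By Lemma \ref{transfer}, the result is a hidden $\lambda$-frame for some $\lambda$ depending only on $\lambda_0$. Fix this $\lambda$.

\emph{Recombining.} Let $(u_i,v_i)$, for $1\le i\le m+1$, be edges of possibly different hidden $\lambda$-frames, and let $x_i\in[a,b]$. Put
\begin{equation}\label{recombine}
y_i=x_i\wedge v_i,\qquad o=\bigvee_i(y_i\wedge u_i)\vee\bigvee_{i<j}(y_i\wedge y_j),\qquad e_i=o\vee y_i.
\end{equation}
This defines a hidden $\lambda_1$-frame of rank $m+1$, where $\lambda_1$ depends only on $\lambda$ and $m$. Indeed, the conditions in $X$ follow from Lemma \ref{transfer}. In any median algebra, $u_i=v_i$ implies $e_i=o$. Since $F$ commutes with these terms up to bounded error and $\|F(u_i)-F(v_i)\|\le\lambda$, this bounds $\|F(e_i)-F(o)\|$.

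For each pair $a,b$, fix a chart $F$ given by $P(m)$ for the error $\lambda_1$. An \emph{$r$-cell} is a hidden $\lambda$-frame of rank $m$ for $F$ whose edges all have length in $[r,r+K]$. For an $r$-cell $\sigma$ with first edge $(u,v)$, define $f_\sigma:X\to[0,1]$ by
\[
f_\sigma(x)=\min\Big\{1,\ \frac1r\max\big\{d(u,z):z\in[u,\m{u,v,x}]\big\}\Big\}.
\]
This function is $(K^2/r)$-Lipschitz, with $f_\sigma(u)=0$ and $f_\sigma(v)=1$. Write $\sigma\prec\tau$ if
\[
f_\tau(x)>\tfrac14\ \Longrightarrow\ f_\sigma(x)\ge\tfrac34\qquad\text{for all }x\in X.
\]
This relation is transitive. For $r\ge4K^2$ it is also irreflexive, because $f_\sigma$ then takes a value in $(\frac14,\frac34)$.

\subsection{Antichains of cells}
As in \cite{B14}, we obtain information at a large finite scale by passing to a rescaled limit.

\begin{lem}\label{antichain}
Let $k=m\cdot10^{42K^2}+1$ and $\eps>0$. For all sufficiently large $r$, and all $a,b$:
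\begin{enumerate}
\item $f_\sigma$ is an $\eps$-quasi-morphism for every $r$-cell $\sigma$;
\item among any $k$ pairwise incomparable $r$-cells there are two, $\sigma$ and $\tau$, with $\sup|f_\sigma-f_\tau|\le\frac14$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that one assertion fails along a sequence $r_j\to\infty$. For each $j$ take the offending pair $a_j,b_j$ and $k$ cells, repeating a single cell in the case of (1). Fix a non-principal ultrafilter $\omega$. Let $X_\omega$ be the set of \emph{all} sequences in $X$, with distance $\lim_\omega d(x_j,y_j)/r_j\in[0,\infty]$ and with points at distance zero identified. This is a median algebra, so the limiting interval $L=[a,b]$ is a distributive lattice.

Each sequence of cells gives points $o,e_1,\dots,e_m\in L$ with $o<e_i$, $d(o,e_i)=1$, and $e_i\wedge e_{i'}=o$ for $i\ne i'$. Say that a prime filter of $L$ \emph{cuts} an edge $(u,v)$ if it contains $v$ but not $u$. Let $\mathcal H$ be the set of prime filters cutting some edge of one of the $k$ limiting cells, ordered by inclusion.

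We claim that $\mathcal H$ has no antichain $H_1,\dots,H_{m+1}$. Otherwise let $H_i$ cut $(u_i,v_i)$. Taking a meet of elements of the sets $H_i\setminus H_{i'}$, choose $x_i$ lying in $H_i$ and in no other $H_{i'}$. In \eqref{recombine}, the point $e_i$ lies in $H_i$, whereas $o$ lies in none of the filters, by primality. Thus $d(o,e_i)>0$ for all $i$. Applying \eqref{recombine} to representative sequences gives hidden $\lambda_1$-frames of rank $m+1$ and unbounded size. This contradicts the choice of the charts.

By Dilworth's theorem, $\mathcal H$ can be partitioned into at most $m$ chains. Each of the $m$ edges of a cell is cut by some filter, and filters cutting different edges of that cell are incomparable. So all the filters cutting a given edge lie in a single chain.

Now let $(u_s,v_s)$ be the first edge of the $s$-th limiting cell, and put $\pi_s=\m{u_s,v_s,\cdot}$. The limit of the corresponding functions is
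\[
f_s(x)=\min\big\{1,\sup\{d(u_s,z):z\in[u_s,\pi_s(x)]\}\big\},
\]
a non-decreasing function of $\pi_s(x)$. Fix one of the chains, and let $I$ be the set of $s$ whose first edge belongs to it. Given $x,y\in L$, we may exchange them so that every filter in the chain containing $x$ also contains $y$. Then $\pi_s(x)\le\pi_s(y)$ simultaneously for all $s\in I$. The same holds for $x,y\in X_\omega$, since $\pi_s$ factors through the projection to $L$.

In particular each $[u_s,v_s]$ is totally ordered, so each $f_s$ is a morphism. This rules out the failure of (1).

For (2), choose the chain so that $\sharp I>10^{42K^2}$. The image $\Gamma$ of $f=(f_s)_{s\in I}$ is a totally ordered subset of $[0,1]^I$. For distinct $s,t\in I$, incomparability gives $x$ with $f_t(x)\ge\frac14$ and $f_s(x)\le\frac34$. Therefore $f(u_t)<f(x)<f(v_s)$. Choose $s$ with $f(u_s)$ least and $t$ with $f(v_t)$ greatest. These two vectors are $(0,\dots,0)$ and $(1,\dots,1)$. So $\Gamma$ is the union of its order intervals from $f(u_s)$ to $f(v_s)$ and from $f(u_t)$ to $f(v_t)$.

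A limit of geodesics joins $u_s$ to $v_s$ by a path of length $1$. Its image under $f$ contains the first order interval, by the intermediate value theorem applied to the sum of the coordinates. The same applies to $t$. As $f$ is $K^2$-Lipschitz, $\Gamma$ has a $\frac1{20}$-dense subset with at most $42K^2$ points. By the pigeonhole principle two coordinates agree to within $\frac1{10}$ on this subset, and hence to within $\frac15$ on $\Gamma$. But the failure of (2) gives a point of $X_\omega$ at which they differ by at least $\frac14$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{chart}]
We first finish the induction. Put $\eps=1/(4\lambda+4)$, and take $r\ge K^2/\eps$ large enough for Lemma \ref{antichain}. For a cell with first edge $(u,v)$, the points $\m{u,v,a}$ and $\m{u,v,b}$ are uniformly close to $u$ and $v$. So we may also assume that $f_\sigma(a)\le\frac14$ and $f_\sigma(b)\ge\frac34$ for all $r$-cells.

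Let $\theta(t)=\m{0,1,t}$ for $t\in\R$, and put $g_\sigma=\theta(2f_\sigma-\frac12)$. This is a $2\eps$-Lipschitz $2\eps$-quasi-morphism. For a chain $\sigma_1\prec\dots\prec\sigma_l$, put $G=\sum_i g_{\sigma_i}$. Wherever a summand is positive, all earlier summands equal $1$. Hence
\begin{equation}\label{clamp}
g_{\sigma_i}=\theta(G-i+1).
\end{equation}
If $t,t'\in[0,l]$ satisfy $|\theta(t-i+1)-\theta(t'-i+1)|\le2\eps<1$ for all $i$, then $|t-t'|\le4\eps$. Since $\theta$ preserves medians, $G$ is a $4\eps$-quasi-morphism, and it changes by at most $4\eps$ along an edge of $X$. Thus $(\lambda+1)G$ is a chart. Also $l=G(b)-G(a)\le d(a,b)$, so all chains are finite.

Choose a maximal family $\mathcal S$ of $r$-cells such that $\sup|f_\sigma-f_\tau|>\frac14$ for distinct members. By Lemma \ref{antichain} and Dilworth's theorem it is a union of $k$ chains, some possibly empty. Let $G_1,\dots,G_k$ be their functions, and define the chart
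\[
F'=\big(F,(\lambda+1)G_1,\dots,(\lambda+1)G_k\big).
\]
If $(u,v)$ is the first edge of any $r$-cell, maximality gives $\sigma\in\mathcal S$ with $g_\sigma(u)=0$ and $g_\sigma(v)=1$. By \eqref{clamp}, $\|F'(u)-F'(v)\|\ge\lambda+1$. On the other hand, a hidden $\lambda_0$-frame for $F'$ of rank $m$ and size at least $r$ would shrink to an $r$-cell with $\|F'(u)-F'(v)\|\le\lambda$. So there is no such frame. As $k$ does not depend on $\lambda_0$, this proves $P(m-1)$.

Finally, let $F$ be any chart, and let $x,y\in[a,b]$ satisfy $\|F(x)-F(y)\|\le\lambda$. Then $(x\wedge y,b;x)$ and $(x\wedge y,b;y)$ are hidden frames of rank $1$, with error depending only on $\lambda$. So $P(0)$ implies the proposition.
\end{proof}

\section{Cubical models and interval growth}\label{models}

The charts give a model for a hull inside $\Z^N$, with $N$ large. We first show how to lower the dimension of such a model to the rank.

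\subsection{Reducing the dimension}
Let $M$ be a finite median subalgebra of $\Z^N$. A \emph{slab} $(c,s,t)$ consists of a coordinate $c$ and integers $s<t$. Its \emph{width} is $t-s$, and its \emph{sides} are $\{y\in M:y_c\le s\}$ and $\{y\in M:y_c\ge t\}$, which we require to be non-empty. A family of slabs \emph{crosses} if every choice of one side from each has non-empty intersection. Note that edge geodesics of $M$ are monotone in every coordinate.

\begin{lem}\label{reduce}
Suppose that adjacent vertices of $M$ differ by at most $1$ in each coordinate, and that no $n+1$ slabs of width at least $R_0\in\mathbb N$ cross. Then there is a surjective morphism from $M$ to a CAT(0) cube complex $Q$ of dimension at most $n$ which is a quasi-isometry, with constants depending only on $N,n,R_0$.
\end{lem}

\begin{proof}
Put $T=N(2N)^n$. For $1\le k\le n+1$ define
\[
\ell_k=(n+2)TR_{k-1},\qquad R_k=2R_{k-1}+\ell_k,
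\]
and let $D=\prod_k\ell_k$. Call a set $\mathcal S$ of slabs of width one \emph{admissible} if, for each $0\le k\le n+1$, no $k$ members of $\mathcal S$ form a crossing family with $n+1-k$ slabs of width at least $R_k$. The empty set is admissible. Take a maximal admissible $\mathcal S$, and let $Q$ be the image of the natural morphism $M\to\{0,1\}^{\mathcal S}$. The case $k=n+1$ gives $\dim Q\le n$.

Geodesics map to geodesics with pauses, so it suffices to show that no geodesic of length $D$ lies in a fibre. Suppose one does. For each of its edges choose a slab $h$ of width one separating the endpoints. These slabs are distinct and are not in $\mathcal S$. By maximality, each $h$ belongs to a crossing family with $n$ \emph{companions}: $k-1$ members of $\mathcal S$, listed first, and $n+1-k$ slabs of width at least $R_k$. Fix such a family, and call $k\in\{1,\dots,n+1\}$ the index of the edge.

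We claim that a subpath of length $\ell_k$ has at most $TR_{k-1}$ edges of index $k$. Let $u,v$ be its ends. Since $\|u-v\|\le\ell_k$, each wide companion of such an edge has a subslab of width $R_{k-1}$, at one of its two ends, with $u$ and $v$ in the same side. Replace the companion by this subslab; the family still crosses. Every companion now has a \emph{near} side containing $u,v$, and a \emph{far} side.

Record the coordinate of $h$ and, for each companion, its coordinate and whether its near side is the upper or the lower one. There are at most $T$ possible records. If the claim fails, two edges have the same record and have slabs $(c,s,s+1)$ and $(c,s',s'+1)$ with $s'\ge s+R_{k-1}$. From each pair of corresponding companions keep the one with the larger far side.

The $n$ slabs we have kept form a crossing family with $(c,s,s'+1)$. To see this, prescribe a side of each. Choose $y$ in the corresponding sides of the first edge's companions, with $y_c\le s$. Choose $y'$ in the corresponding sides of the second edge's companions, with $y'_c\ge s'+1$. Choose $w\in\{u,v\}$ in the prescribed side of $(c,s,s'+1)$. A prescribed far side contains $y$ and $y'$. Every other prescribed side contains $w$ and one of $y,y'$. So $\m{y,y',w}$ lies in them all. This contradicts admissibility for $k-1$, and proves the claim.

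Each of the $n+1$ indices therefore accounts for at most $D/(n+2)$ of the $D$ edges, which is impossible.
\end{proof}

\subsection{Models for hulls}
We use the fact that an approximate median subalgebra of $\Z^N$ is close to a genuine one; compare \cite{B18,HP}. We include the short argument, which follows that of Baker and Pixley \cite{BP}.

\begin{proof}[Proof of Theorem \ref{hulls}]
We may assume that $n\ge1$ and $p\ge2$. Here ``uniform'' means depending only on $X$ and $p$. Put $g(x)=\m{a_1,\dots,a_p;x}$ and $\pi_{ij}=\m{a_i,a_j,\cdot}$. In $\{0,1\}$ the map $g$ is constant if the $a_i$ all agree, and is the identity otherwise. So by Lemma \ref{transfer}, $g$ is a uniform quasi-morphism, $g\circ g$ is uniformly close to $g$, and $\pi_{ij}\circ g$ is uniformly close to $\pi_{ij}$. Moreover, bounds on all the distances $d(\pi_{ij}x,\pi_{ij}y)$ give a bound on $d(gx,gy)$.

Let $N$ be $\binom p2$ times the dimension in Proposition \ref{chart}. For $i<j$, take the chart $F_{ij}$ which that proposition gives for $a_i,a_j$ and $\lambda=4N+5$. Define $\Phi:X\to\Z^N$ by
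\[
\Phi(x)=\Big(\big\lfloor\m{F_{ij}(a_i),F_{ij}(a_j),F_{ij}(x)}\big\rfloor\Big)_{i<j}.
\]
This is a chart, and it is $2$-close to $(F_{ij}\circ\pi_{ij})_{i<j}$. Hence $\Phi\circ g$ is uniformly close to $\Phi$, and there is a uniform $R'$ such that
\begin{equation}\label{proper}
\|\Phi(x)-\Phi(y)\|\le4N+1\ \Longrightarrow\ d(gx,gy)\le R'.
\end{equation}

Let $M$ be the finite subalgebra generated by $\Phi(X)$. For $z\in M$, consider the $2N$ half-spaces $\{y_c\ge z_c\}$ and $\{y_c\le z_c\}$. Any two of them contain a common point of $\Phi(X)$, since the complement of their intersection is a subalgebra. By induction, for any $j\ge2$ of them there is $x\in X$ with $\Phi(x)$ within $j-2$ of each. Indeed, omit three of the half-spaces in turn, and take the median in $X$ of the three resulting points. So we may choose $x_z\in X$ with $\|\Phi(x_z)-z\|\le2N$.

Since $X$ is connected, each coordinate maps $M$ onto an interval of integers. If $y,z\in M$ differ by at least $2$ in some coordinate, there is thus $w\in M$ with $\m{y,z,w}\ne y,z$. So adjacent vertices differ by at most $1$ in each coordinate. As geodesics are monotone, the edge-path metric of $M$ satisfies $\|y-z\|\le d_M(y,z)\le N\|y-z\|$.

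Define $\Psi:M\to H(A)$ by $\Psi(z)=g(x_z)$. By \eqref{proper} it is $R'$-Lipschitz, and $\Psi\circ\Phi$ is $R'$-close to $g$. Also $\Phi\circ\Psi$ is uniformly close to the identity. Hence $\Psi$ is a uniform quasi-isometry. It is a uniform quasi-morphism by \eqref{proper}, because $\Phi\m{x_y,x_z,x_w}$ is within $2N+1$ of $\m{y,z,w}$.

Suppose that $n+1$ slabs of width at least $W$ cross in $M$. Choose $q_0$ in all the lower sides and $q$ in all the upper sides. Choose $z_i$ in the upper side of the $i$-th slab and the lower sides of the others; after projecting, we may assume $z_i\in[q_0,q]$. In this lattice put $o=\bigvee_{i<j}(z_i\wedge z_j)$ and $e_i=o\vee z_i$. Then $(o,q;e_1,\dots,e_{n+1})$ is a $0$-frame of size at least $W$. Applying $\Psi$ and Proposition \ref{frames} bounds $W$ uniformly.

Lemma \ref{reduce} now gives $M\to Q$. The required map is any section $Q\to M$ followed by $\Psi$.
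\end{proof}

\subsection{Growth of intervals}

\begin{proof}[Proof of Theorem \ref{rank}]
The rank $n$ is finite by Propositions \ref{bound} and \ref{frames}. If $n=0$ then $X$ is finite, so assume $n\ge1$. We may again use the graph metric.

For $A=(a,b)$, the algebra $M$ above is the interval between $\Phi(a)$ and $\Phi(b)$. So $Q$ is an interval, with at most $Nd(a,b)$ hyperplanes. As in \cite{BCGNW}, Dilworth's theorem splits these into $n$ chains, and a vertex is determined by its position in each chain. Thus $\sharp Q\le(Nd(a,b)+1)^n$. The image of $Q$ is uniformly dense in $[a,b]$, so bounded geometry gives the upper bound.

The lower bound is contained in the proof of \cite[Theorem 4.15]{NWZ}; here is the argument. By Proposition \ref{frames} and shrinking, for every $s\ge1$ there is a frame $(o,q;e_1,\dots,e_n)$ with uniform error and edge lengths in $[s,s+K]$. Put $b=\m{e_1,\dots,e_n;q}$, so that $d(o,b)=O(s)$. Each $[o,e_i]$ has at least $s/K$ points. For $x_i\in[o,e_i]$, the point $y=\m{o,\m{x_1,\dots,x_n;q},b}$ lies in $[o,b]$, and $\m{o,y,e_i}$ is uniformly close to $x_i$ by Lemma \ref{transfer}. So each $y$ arises from boundedly many tuples, and $\sharp[o,b]$ is at least a constant times $s^n$.
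\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (1) is Theorem \ref{qg}. Parts (2) and (4) then follow from Theorem \ref{rank}, and part (3) from Theorem \ref{hulls}.
\end{proof}

\section{A coarse median algebra with no global model}\label{example}

We build spaces in which any cubulation must have many pairwise crossing hyperplanes. At each stage we provide a continuation for every choice the cubulation might have made. This idea is in the spirit of Burling's construction, which Chepoi and Hagen \cite{CH} used to obstruct embeddings of cube complexes in products of trees.

\subsection{The construction}
In this section a \emph{complex} is the whole of a finite CAT(0) cube complex, with a positive width assigned to each hyperplane and with the resulting $\ell^1$-metric. It is a geodesic median space. We subdivide when necessary. Products of complexes are complexes, as are gluings of two complexes along convex subcomplexes. The \emph{gate map} to a convex subcomplex is the nearest point projection.

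Call a family of spaces \emph{tame} if there is $r_0$ such that, for each $r$, all $r$-balls in its members are covered by a bounded number of $r_0$-balls. We will use the following observation.

\begin{quote}
$(*)$ Glue members of a tame family along convex subsets in the pattern of a tree. Suppose that within each piece the gluing sets are at mutual distance at least $1$, and that an $r$-ball meets at most $2r+3$ of them. Then the resulting spaces form a tame family.
\end{quote}

\noindent Indeed, an $r$-ball meets a number of pieces bounded in terms of $r$, and each piece is isometrically embedded.

Fix positive integers $h,R$, and put $\eps=1/(h+1)$ and $L=R/\eps$. Tameness will always be uniform in $h$ and $R$. The intervals called supports, spines, blocks and zones below are closed, with integer endpoints.

A \emph{book} is a finite rooted tree of \emph{pages} $\alpha=J_\alpha\times[-1,R]$. The interval $J_\alpha$ is the \emph{support} of $\alpha$. The children $\beta$ of $\alpha$ have disjoint supports contained in $J_\alpha$. Each has a \emph{label} $i\in\{0,\dots,L\}$, and its bottom $J_\beta\times\{-1\}$ is glued to $J_\beta\times\{i\eps\}\subseteq\alpha$. A \emph{comb} is an interval, its \emph{spine}, with books attached along the bottoms of their roots to disjoint subintervals. Books and combs are tame by $(*)$.

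A \emph{$(k,m)$-state}, for $k\le h+1$, is a complex $Z$ together with:
\begin{itemize}
\item at most $k$ hyperplanes of width $\eps$ whose collapse turns $Z$ into a comb;
\item $m$ disjoint subintervals of the spine, called \emph{blocks}, such that each book of the comb is attached inside a block.
\end{itemize}
States are tame because $k\eps\le1$. For a subinterval $I$ of the spine, let $Z_I$ be the convex part of $Z$ which projects to $I$.

Given $m'$, take $m$ so large that over the spine of any state with $m$ blocks we can choose a new book $B$ as follows. It has generations $0,\dots,h$, its root is supported on the whole spine, and the support of every page contains a block. For each page $\alpha$ of generation less than $h$, the interval $J_\alpha$ contains $Lm'$ disjoint \emph{zones}. Each zone contains the supports of $L+1$ children of $\alpha$, labelled $0,\dots,L$, and one \emph{distinguished} block disjoint from the supports of all children. Such an $m$ exists by induction on the number of generations.

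Let $Z*B$ be obtained by gluing the spaces $Z_{J_\alpha}\times[-1,R]$, which we still call pages, in the pattern of $B$. It contains $Z$ as the bottom of the root. These complexes are tame by $(*)$.

A \emph{choice} consists of a page $\alpha$ of generation less than $h$, a label $i<L$, and $m'$ zones of $\alpha$. It determines a subcomplex $Z'\subseteq Z*B$ as follows. In the comb of $Z$, take the union of $J_\alpha$ and the books attached in the distinguished blocks of the chosen zones. Let $Z^\circ\subseteq Z$ be its preimage. Then $Z'$ is the union of:
\begin{itemize}
\item $Z^\circ\times[i\eps,(i+1)\eps]$ in the page $\alpha$;
\item $(Z^\circ\cap Z_{J_\beta})\times[-1,R]$ in the page $\beta$, where $\beta$ runs over the children labelled $i$ or $i+1$ in the chosen zones and over all their descendants.
\end{itemize}
This set is convex, since $Z*B$ is a subalgebra of the product of $Z$ with a tree and $Z'$ is its intersection with the product of $Z^\circ$ with a subtree. Collapse the old marked hyperplanes and the new factor $[i\eps,(i+1)\eps]$. The result is a comb, because the supports $J_\beta$ avoid the distinguished blocks. Hence $Z'$ is a $(k+1,m')$-state, with the chosen zones as its blocks.

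Put $m_{h+1}=1$, and obtain $m_k$ from $m_{k+1}$ as $m$ was obtained from $m'$. Start with an interval, regarded as a $(0,m_0)$-state. To each $(k,m_k)$-state $Z$ with $k\le h$, attach the piece $(Z*B)\times[0,\ell]$ along $Z\times\{0\}$, where $\ell$ is the number of choices. For the $j$-th choice, $1\le j\le\ell$, regard $Z'\times\{j\}$ as a new state, and continue. This produces a complex $X_{h,R}$. By $(*)$, the family of all $X_{h,R}$ is tame.

\subsection{Forcing hyperplanes to cross}
For each page $\alpha$ of each $Z*B$ used above, let $t_\alpha:X_{h,R}\to[0,R]$ be the gate map to a vertical segment $\{z\}\times[0,R]$ in that page. Two subsets \emph{cross} if they and their complements have all four intersections non-empty.

\begin{lem}\label{force}
Suppose that for each page $\alpha$ a set $U_\alpha\subseteq X_{h,R}$ contains $\{t_\alpha=R\}$ and misses $\{t_\alpha=0\}$. Then some $h+1$ of these sets cross pairwise.
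\end{lem}

\begin{proof}
Suppose not. For a state $Z$, let $\hat Z$ be the union of $Z$ and everything subsequently built on it. Say that $U$ \emph{splits} a block $I$ if there are $z,z'\in Z_I$ such that the fibre of the gate map $\hat Z\to Z$ over $z$ lies in $U$, while the fibre over $z'$ misses $U$.

We find, by induction on $k$, a $(k,m_k)$-state and $k$ pairwise crossing sets $U_\alpha$, each of which splits every block. The case $k=0$ is trivial, and $k=h+1$ is a contradiction. Suppose that $Z$ has been found for some $k\le h$, and consider the pages of $Z*B$.

There is a page $\alpha$ of generation less than $h$ such that the subtree at each child $\beta$ contains a page $\gamma(\beta)$ for which $U_{\gamma(\beta)}$ does not cross $U_\alpha$. Otherwise, starting at the root and repeatedly passing to a child with no such page would give $h+1$ pairwise crossing sets.

The function $t_{\gamma(\beta)}$ vanishes on the page $\alpha$, which meets both $U_\alpha$ and its complement. So $U_{\gamma(\beta)}$ either misses $U_\alpha$ or is contained in it. Looking at the top of the page $\gamma(\beta)$ shows that the first alternative holds when $\beta$ has label $0$, and the second when it has label $L$. Each zone therefore has a label $i$ for which the first alternative holds at $i$ and the second at $i+1$. Some $i$ serves for $m_{k+1}$ zones. Let $Z'$ be the state given by this choice.

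Since $\hat Z'$ is attached to the rest of the complex along $Z'$, the gate map to $Z$ and the functions $t_{\gamma(\beta)}$ are constant on the fibres of $\hat Z'\to Z'$. Each old set splits the distinguished block of a chosen zone, and so splits that zone as a block of $Z'$. The set $U_\alpha$ splits it too: use points of $Z'$ at the tops of the pages $\gamma(\beta)$, for the children $\beta$ labelled $i$ and $i+1$.

Finally, $J_\alpha$ contains a block of $Z$. Each old set therefore contains one whole vertical segment of $\alpha$ and misses another, so it crosses $U_\alpha$. This completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{noglobal}]
Attach the complexes $X_{h,R}$, each at one point, to distinct integer points of a ray. This gives a tame geodesic median space $W$. Let $X$ be a maximal $3r_0$-separated subset, and define its operator by moving each median to a nearby point of $X$, fixing those already in $X$. Then $X$ is a quasi-geodesic coarse median space of bounded geometry. By \cite[Theorems 1.5 and 6.7]{NWZ}, such a space is a bounded valency coarse median algebra whose induced metric is quasi-isometric to the given one. It suffices to prove the two assertions for $W$.

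Suppose that $F$ is a quasi-isometric embedding of $W$ in the vertex set of a CAT(0) cube complex of dimension at most $h$, and a $C$-quasi-morphism with $C$ an integer. Take $R$ large. For a page $\alpha$ of $X_{h,R}$, let $u$ and $v$ be the lower and upper ends of the segment defining $t_\alpha$. By Dilworth's theorem, $F(u)$ and $F(v)$ are separated by a chain of $2C+1$ hyperplanes. Let $H$ be the half-space of the middle one containing $F(v)$. It contains the $C$-ball about $F(v)$ and misses the $C$-ball about $F(u)$.

If $t_\alpha(x)=R$ then $\m{u,v,x}=v$, so $\m{F(u),F(v),F(x)}\in H$, and hence $F(x)\in H$. Similarly $t_\alpha(x)=0$ gives $F(x)\notin H$. Applying Lemma \ref{force} to the sets $U_\alpha=F^{-1}(H)\cap X_{h,R}$ gives $h+1$ pairwise crossing hyperplanes, a contradiction.

Lastly, suppose that $W$ has a coarsely median-preserving quasi-isometry to a CAT(0) cube complex $Y$. By Theorem \ref{rank}, $Y$ has finite rank $n$ as a coarse median space. A cube of dimension $(n+1)s$ contains a $0$-frame of rank $n+1$ and size $s$. So $Y$ is finite dimensional, and this case has been excluded.
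\end{proof}

\begin{thebibliography}{99}
\bibitem{BP} K. A. Baker and A. F. Pixley, \emph{Polynomial interpolation and the Chinese remainder theorem for algebraic systems}, Math. Z. 143 (1975).
\bibitem{BHS} J. Behrstock, M. F. Hagen and A. Sisto, \emph{Quasiflats in hierarchically hyperbolic spaces}, Duke Math. J. 170 (2021).
\bibitem{B13} B. H. Bowditch, \emph{Coarse median spaces and groups}, Pacific J. Math. 261 (2013).
\bibitem{B14} B. H. Bowditch, \emph{Embedding median algebras in products of trees}, Geom. Dedicata 170 (2014).
\bibitem{B18} B. H. Bowditch, \emph{Convex hulls in coarse median spaces}, preprint, University of Warwick.
\bibitem{BCGNW} J. Brodzki, S. J. Campbell, E. Guentner, G. A. Niblo and N. J. Wright, \emph{Property A and CAT(0) cube complexes}, J. Funct. Anal. 256 (2009).
\bibitem{CH} V. Chepoi and M. F. Hagen, \emph{On embeddings of CAT(0) cube complexes into products of trees via colouring hyperplanes}, J. Combin. Theory Ser. B 103 (2013).
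\bibitem{Dil} R. P. Dilworth, \emph{A decomposition theorem for partially ordered sets}, Ann. of Math. 51 (1950).
\bibitem{HHP} T. Haettel, N. Hoda and H. Petyt, \emph{Coarse injectivity, hierarchical hyperbolicity, and semihyperbolicity}, arXiv:2009.14053.
\bibitem{HP} M. Hagen and H. Petyt, \emph{Projection complexes and quasimedian maps}, arXiv:2108.13232.
\bibitem{MY} S. Moran and A. Yehudayoff, \emph{Sample compression schemes for VC classes}, J. ACM 63 (2016).
\bibitem{NWZ4} G. A. Niblo, N. Wright and J. Zhang, \emph{A four point characterisation for coarse median spaces}, Groups Geom. Dyn. 13 (2019); arXiv:1708.06960.
\bibitem{NWZ} G. A. Niblo, N. Wright and J. Zhang, \emph{Coarse median algebras: the intrinsic geometry of coarse median spaces and their intervals}, Selecta Math. 27 (2021); arXiv:1802.02499.
\bibitem{P} H. Petyt, \emph{Mapping class groups are quasicubical}, arXiv:2112.10681.
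\bibitem{PZ} H. Petyt and A. Zalloum, \emph{Constructing metric spaces from systems of walls}, with an appendix with D. Spriano, arXiv:2404.12057.
\bibitem{Rol} M. Roller, \emph{Poc sets, median algebras and group actions}, Habilitationsschrift, Regensburg, 1998.
\bibitem{San} P. O. Santos, \emph{A centroid framework for operator-valued Haagerup inequalities}, arXiv:2608.26643.
\bibitem{SW} J. \v Spakula and N. Wright, \emph{Coarse medians and Property A}, Algebr. Geom. Topol. 17 (2017).
\end{thebibliography}
\end{document}
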